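\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\cdim}{cdim}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\cores}{cor}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
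\newcommand{\fe}{\mathfrak e}
\newcommand{\fp}{\mathfrak p}

\begin{document}

\title[Canonical dimension is not additive]
{\textbf{Canonical dimension is not additive over the primary
components of a division algebra}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{CKM} Colliot-Th\'el\`ene, Karpenko and Merkurjev conjectured
that the Severi--Brauer variety of a division algebra of degree
$q_1\cdots q_r$, where the $q_i$ are powers of distinct primes, has
canonical dimension $\sum(q_i-1)$. This is known in prime power degree
and in degree $6$. We show that the conjecture is false. For every odd
prime power $q$ and every large $N$ we construct a division algebra of
degree $2^Nq$ whose canonical dimension is at most $2^N+q-3$. It
follows that there are counterexamples whose degree has any prescribed
odd part greater than $1$.
\end{abstract}

\maketitle

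\section{\textbf{Mathematical background}}

All fields have characteristic zero. Our references are \cite{KMRT}
for algebras with involution and \cite{Lam} for quadratic forms. The
Severi--Brauer variety $\SB(A)$ of a central simple $F$-algebra $A$
has dimension $\deg(A)-1$. It has a point over an extension of $F$
exactly when that extension splits $A$.

\begin{defn}
The canonical dimension $\cdim(X)$ of a smooth projective
geometrically integral $F$-variety $X$ is the least dimension of the
closure of the image of a rational map $X\dashrightarrow X$. We write
$\cdim(A)=\cdim(\SB(A))$.
\end{defn}

\begin{rem}\label{split}
The notion is due to Berhuy and Reichstein \cite{BR}. The number
$\cdim(X)$ is also the least $d$ such that every field over which $X$
has a point contains a subfield of transcendence degree at most $d$
over $F$ with the same property; see \cite{KM} and \cite{Me}. Hence if
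$A_1$ and $A_2$ have coprime degrees, then
$$\cdim(A_1\otimes A_2)=\cdim\big(\SB(A_1)\times\SB(A_2)\big)
\le\cdim(A_1)+\cdim(A_2).$$
\end{rem}

\begin{conj}[\cite{CKM}; see also \cite{Me}]\label{conj}
Let $A$ be a central division algebra of degree $q_1\cdots q_r$, where
the $q_i$ are powers of distinct primes. Then
$\cdim(A)=(q_1-1)+\dots+(q_r-1)$.
\end{conj}

\begin{rem}
The case $r=1$ is a theorem of Karpenko \cite{Ka}. Degree $6$ is
settled in \cite{CKM} through the classification of rational surfaces.
As far as we know, no other degree has been decided.
\end{rem}

\begin{rem}
Our plan resembles Matzri's proof \cite{Ma} that dihedral algebras of
degree five are cyclic. He works in a linear subspace of the algebra,
found by Rowen and Saltman \cite{RS}, on which the problem reduces to
one cubic equation. He solves it over a tower of quadratic extensions,
and descends inside the span of the conjugate solutions.

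Our argument is analogous, with the even and odd primes exchanged. Our
subspace is the space of vectors in a Clifford algebra, and on it the
problem reduces to one quadratic equation. We solve that equation over
an extension of odd degree, at a point of a Severi--Brauer variety
built from conjugate points, and then descend. The solution costs only
a tower of quadratic extensions of the center, which cannot split the
odd part of the algebra.
\end{rem}

We will use the following three standard facts.

\begin{thm}[Springer; see \cite{Lam}]\label{springer}
A quadratic form which is isotropic over a field extension of odd
degree is isotropic.
\end{thm}

\begin{thm}[Witt, Nakayama; see \cite{JW}]\label{index}
Let $C$ be a central simple $F$-algebra, let
$d_1,\dots,d_m\in F^\times$, and put
$Z=F(\sqrt{d_1},\dots,\sqrt{d_m})$. Over the rational function field
$F(z_1,\dots,z_m)$, the product of $C$ and the quaternion algebras
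$(d_i,z_i)$ has index $[Z:F]\cdot\ind(C_Z)$.
\end{thm}

\begin{rem}\label{clifford}
Let $\psi=\langle\pm t_1,\dots,\pm t_m\rangle$ over the rational
function field $F(t_1,\dots,t_m)$, with $8\mid m$. Its Clifford
algebra is a central localization of a skew polynomial domain, so it
is a central division algebra. The involution $\sigma$ fixing the
vectors is orthogonal, and $\sigma(G)G=\psi(G)$ for every vector $G$.
\end{rem}

\section{\textbf{Some preliminary results}}\label{prelim}

The aim of this section is to show that a function which is close
enough to $1$ is a ratio of two values of a generic quadratic form.
Fix a field $k$ and a Galois extension $M=k(\omega)\ne k$ whose degree
is a power of $2$.

\begin{defn}
A field containing $k$ is \emph{admissible} if it contains no copy of
$M$ over $k$.
\end{defn}

Define forms over $k$ by
$$\nu_2(X_1,X_2)=\N_{M/k}(X_1-\omega X_2),\qquad
\nu_{j+1}=\nu_2\big(\nu_j,X_{j+1}^{\deg\nu_j}\big).$$
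The degree of $\nu_j$ is a power of $2$, and $\nu_j$ has no nontrivial
zero over an admissible field.

Let $K$ be admissible and let $\cF/K$ be purely transcendental of
degree $r\geq1$. Then $\cF$ is admissible too. We call a valuation of
$\cF$ admissible if it is trivial on $K$ and its residue field is
admissible. For such a valuation,
\begin{equation}\label{nu}
\val\nu_j(f_1,\dots,f_j)=\deg\nu_j\cdot\min_i\val f_i .
\end{equation}
Let $H(\cF)$ be the intersection of the admissible valuation rings of
$\cF$. This is a holomorphy ring in the sense of Roquette \cite{Ro},
and the next lemma is known.

\begin{lem}\label{prufer}
Every localization of $H=H(\cF)$ at a prime is an admissible valuation
ring of $\cF$. So nonzero finitely generated fractional ideals of $H$
are invertible, and inclusions between them can be checked at the
admissible valuations.
\end{lem}

\begin{proof}
Let $\fp$ be a prime and $f\in\cF^\times$. By \eqref{nu} the elements
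$f^j/\nu_2(f,1)$, $0\le j\le\deg\nu_2$, lie in $H$. A $k$-linear
combination of them equals $1$, so one of them is a unit in $H_\fp$.
Dividing an adjacent one by it gives $f\in H_\fp$ or
$f^{-1}\in H_\fp$. Thus $H_\fp$ is a valuation ring. Since
$1/\nu_2(f,1)\in H$ for all $f$, the polynomial $\nu_2(X,1)$ has no
root in its residue field.
\end{proof}

Put $\beta_r=\binom{3r-1}{r-1}$. A \emph{block} is a binary quadratic
form over $k$ which is hyperbolic over $M$. The point of the next
lemma is that the number of blocks depends only on the dimension. The
induction resembles Mah\'e's bounds for sums of squares \cite{Mah},
and its first step is a weak form of the bound in \cite{FOS}.

\begin{lem}\label{graded}
Let $T$ be a graded $K$-algebra which is a finite module over
$K[z_1,\dots,z_r]$ for some $z_i\in T_1$. Assume that
$\dim\Proj T<j$ and that no point of $\Proj T$ has an admissible
residue field. Let $\phi$ be an orthogonal sum of $j\beta_r$ blocks.
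Then for all large $d$ the following holds: for every field extension
$K'/K$, every element of $T_{2d}\otimes K'$ equals $\phi(G)$ for some
vector $G$ with entries in $T_d\otimes K'$.
\end{lem}

\begin{proof}
We first show that for all large $d$ there are $\beta_r$ elements
$x_i\in T_d$ with
\begin{equation}\label{few}
T_{2d}=\sum_i x_iT_d .
\end{equation}
Let $T$ be generated as a module in degrees at most $d_0$, and put
$m=\lceil d/2r\rceil$. Take a monomial in the $z_i$ of degree at least
$2d-d_0$ and round its exponents down to multiples of $m$. The
resulting degree exceeds $3d/2-d_0$, which is at least $2rm$ for large
$d$. So the monomial is divisible by the $m$-th power of one of the
$\beta_r$ monomials of degree $2r$. Each of these powers has a divisor
of degree $d$, and these divisors satisfy \eqref{few}.

Now use induction on $j$. If $\Proj T$ is empty, then $T_{2d}=0$ for
large $d$. Otherwise, the local rings at the generic points of
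$\Proj T$ are Artinian, so they contain $M$ by Hensel's lemma. Hence
there is a homogeneous $f\in T$ of positive degree, vanishing at no
generic point, such that the degree zero part of $T[1/f]$ is an
$M$-algebra. Over that ring the first $\beta_r$ blocks $\phi_i$ are
hyperbolic. Multiplying hyperbolic bases by a high power $f^l$, we get
vectors $U_i,U_i'$ with entries in $T_\delta$, $\delta=l\deg f$, such
that
$$\phi_i(xU_i+yU_i')=f^{2l}xy$$
identically in $x$ and $y$.

Apply the induction hypothesis to $T/f^{2l}T$ and the sum $\phi'$ of
the remaining blocks. A given element of $T_{2d}\otimes K'$ is then
$\phi'(G')+f^{2l}P$, with $P$ of degree $2(d-\delta)$. By \eqref{few}
we can write $P=\sum_{i=1}^{\beta_r}x_iy_i$ with all factors of degree
$d-\delta$. Then $f^{2l}P=\sum_i\phi_i(x_iU_i+y_iU_i')$.
\end{proof}

\begin{prop}\label{ratio}
Let $\phi$ be an orthogonal sum of $r\beta_r$ blocks, let $\eps$ be an
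indeterminate, and let $h$ be a quotient of two elements of
$1+\eps H(\cF)[\eps]$. Then for every large $m$, with indeterminates
$s=(s_1,\dots,s_m)$ and
$$\psi=\phi\perp\langle s_1,\dots,s_m\rangle,$$
there are $u_1,\dots,u_{2m}\in1+\eps K(s)[\eps]$ such that
$\psi\perp-h\psi$ is isotropic over
$\cF(s,\eps)(\sqrt{u_1},\dots,\sqrt{u_{2m}})$.
\end{prop}

\begin{proof}
Write $h=h'/h''$ as in the statement, and let $f_i\in H(\cF)$ be the
coefficients of $h'$ and $h''$. By resolution of singularities, $\cF$
has a smooth projective model $W$ on which every $f_i$ is a morphism
to $\mathbb P^1$. The local ring at any point of $W$ is regular, so it
is dominated by a valuation ring with the same residue field. Hence no
point with admissible residue field is a pole of any $f_i$.

Let $S$ be the ring of sections of the powers of a very ample line
bundle on $W$. Cut out the union of the poles by $j\geq2$ elements of
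$S$ of one positive degree, substitute them in $\nu_j$, and let $\ell$
be a high power of the result. Then $\ell f_i\in S$ for all $i$, and
$\ell$ vanishes at no point with admissible residue field. In
particular $\ell\neq0$. So Lemma \ref{graded} applies to $T=S/\ell S$
and $\phi$. Choose $d$ as in that lemma, and so large that
$S_dS_d=S_{2d}$. For every large $m$ there are then
$g_1,\dots,g_m\in S_d$ whose squares span $S_{2d}$.

Use the lemma with $K'=K(s)$ to represent $-\sum s_jg_j^2$ modulo
$\ell$. We get a vector $G$ with entries in $S_d\otimes K(s)$ such
that
$$P=\phi(G)+\sum_j s_jg_j^2$$
is divisible by $\ell$. Therefore each $Pf_i$ lies in
$S_{2d}\otimes K(s)$, and so is a $K(s)$-linear combination of the
$g_j^2$. This gives
$$Ph'=\phi(G)+\sum_j s_ju_jg_j^2,\qquad
Ph''=\phi(G)+\sum_j s_ju_{m+j}g_j^2$$
with $u_j\in1+\eps K(s)[\eps]$. After adjoining the $\sqrt{u_j}$, both
right hand sides are values of $\psi$ at nonzero vectors, and the
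first is $h$ times the second. It remains to divide the two vectors by
a nonzero element of $S_d$.
\end{proof}

\section{\textbf{Solving one equation}}\label{one}

Fix an odd prime power $q>1$ and choose $n$ with $q\mid2^n-1$. Let
$I=\mathbb F_{2^n}$, and let $\Gamma$ be the group of permutations of
$I$ generated by the translations and by the multiplication $\rho$ by
an element of order $q$. The stabilizer of $0$ is
$\langle\rho\rangle$, and \emph{$\Gamma$ acts freely on ordered pairs
of distinct elements of $I$}.

Let $k_0$ be any field having a Galois field extension $K_0$ with
group $\Gamma$. Put $r=2^n+q-2$, take indeterminates
$t=(t_1,\dots,t_{2r\beta_r})$, and set
$$k=k_0(t),\qquad K=K_0(t),\qquad
M=k(\sqrt{t_1t_2},\sqrt{t_3t_4},\dots).$$
Then $K$ is admissible, and
$\phi=\langle t_1,-t_2,t_3,-t_4,\dots\rangle$ is a sum of $r\beta_r$
blocks. Let $E=k(\theta)$ be the fixed field of $\rho$ and
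$L=k(\lambda)$ the fixed field of the translations. So $[E:k]=2^n$,
the extension $L/k$ is cyclic of degree $q$, and $K=E\otimes_kL$.

Whenever an element $f$ is fixed by $\rho$, we write $f_i$ for its
image under translation by $i\in I$. Thus $f_0=f$ and
$\gamma(f_i)=f_{\gamma i}$ for $\gamma\in\Gamma$.

Let $\eps$ be an indeterminate and $b=1+\eps$. Consider the semilinear
map
$$(v_1,\dots,v_q)\mapsto(b\rho(v_q),\rho(v_1),\dots,\rho(v_{q-1}))$$
of $L(\eps)^q$. Its $q$-th power is $b$, so at $\eps=0$ it fixes a
basis of $L^q$. From now on we use coordinates in that basis. The map
becomes $v\mapsto J\rho(v)$, where
\begin{equation}\label{J}
J\in1+\eps M_q(L),\qquad J\rho(J)\cdots\rho^{q-1}(J)=b .
\end{equation}
It defines a twisted form $\SB(B)$ of $\mathbb P^{q-1}$, where $B$ is
the cyclic $k(\eps)$-algebra $(L(\eps),\rho,b)$ or its opposite. Since
$b$ is an indeterminate, $B$ is a division algebra. The points of
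$\SB(B)$ are the lines stable under $v\mapsto J\rho(v)$.

Let $\Omega_0$ be the function field over $k(\eps)$ of the product of
$\SB(B)$ and the affine space of elements of trace $1$ in $E$. Let $y$
and $\zeta$ be the generic points of these factors. Then
$K\otimes_k\Omega_0=\cF(\eps)$, where
$$\cF_1=K(\zeta_i:i\in I),\qquad \cF=\cF_1(y_2/y_1,\dots,y_q/y_1).$$
The field $\cF$ is purely transcendental of degree $r$ over $K$. The
group $\Gamma$ acts on $\cF(\eps)$: it permutes the $\zeta_i$, the
translations fix $y$, and $\rho(y)=J^{-1}y$ projectively.

Put $H_1=H(\cF_1)$, which is stable under $\Gamma$. Let $H'$ be the
ring generated by $H_1$ and the functions $g(y)/\nu_q(y)$, where $g$
is a monomial of degree $\deg\nu_q$. By \eqref{nu},
$H'\subset H(\cF)$. Let $\cO\subset\cF(\eps)$ be obtained from
$H'[\eps]$ by inverting the elements of $1+\eps H'[\eps]$. Then $\eps$
lies in the Jacobson radical of $\cO$, and $\cO/\eps\cO=H'$.

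\begin{lem}\label{theta}
The ring $\cO$ is stable under $\Gamma$. There are $x\in1+\eps\cO$ and
$\Theta\in1+\eps M_q(\cO)$, both fixed by the translations, such that
$J\rho(\Theta)=x\Theta$.
\end{lem}

\begin{proof}
By \eqref{J}, $x'=\nu_q(J^{-1}y)/\nu_q(y)$ lies in $1+\eps\cO$ and so
is a unit. Hence $\rho(H')\subset\cO$, and the first claim follows.

Put $d=\deg\nu_q$. The product $x'\rho(x')\cdots\rho^{q-1}(x')$
telescopes to $b^{-d}$. Since $d$ is a power of $2$ and $q$ is odd, a
suitable product $x$ of a power of $x'$ and a power of $b$ satisfies
$x\rho(x)\cdots\rho^{q-1}(x)=b$. Put $J'=x^{-1}J$. Then
$J'\rho(J')\cdots\rho^{q-1}(J')=1$, so
$$\Theta=\frac1q\sum_{l=0}^{q-1}J'\rho(J')\cdots\rho^{l-1}(J')$$
satisfies $J'\rho(\Theta)=\Theta$. It is congruent to $1$ modulo
$\eps$.
\end{proof}

Choose a power $\nu$ of $\nu_2$ such that $e=1+\deg\nu$ is divisible
by $q$. Put
$$\overline R(v)=(\theta v_2-v_1)\,\nu(v_1,v_2),\qquad
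\kappa=(\theta,1,\lambda,0,\dots,0)\in K^q .$$

\begin{lem}\label{R}
There is a form $R$ of degree $e$ over $K[\eps]_{(\eps)}$ such that
$R\equiv\overline R$ modulo $\eps$, $R(\kappa)=0$, and
\begin{equation}\label{Req}
R(J\rho(v))=b^{e/q}\rho(R(v))\qquad\text{for all }v\in\cF(\eps)^q.
\end{equation}
\end{lem}

\begin{proof}
On forms of degree $e$, the operator
$R\mapsto b^{e/q}\rho(R)\circ J^{-1}$ is semilinear, and its $q$-th
power is the identity by \eqref{J}. Its fixed forms satisfy
\eqref{Req}. By Galois descent they form a free
$E[\eps]_{(\eps)}$-module, whose reduction modulo $\eps$ is the space
of all forms of degree $e$ over $E$.

Evaluation at $\kappa$ maps this module to $K[\eps]_{(\eps)}$. Since
$e\geq q$, the image of the reduced map contains
$1,\lambda,\dots,\lambda^{q-1}$. So the evaluation is a surjection of
free modules, and every element of the kernel of the reduced map lifts
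to its kernel. This applies to $\overline R$.
\end{proof}

Write $R_i$ for the image of $R$ under translation by $i$. We want to
solve the equation $\sum_i\zeta_iR_i(v)=0$ after rescaling the
$\zeta_i$. The difficulty lies at the valuations where one $\zeta_i$
has smaller value than all the others. We first rescale by squares so
that $\Gamma$ acts freely on that locus.

The $K$-span of the $\zeta_j$, $j\ne0$, has a basis fixed by $\rho$.
Let $\mu$ be the value of $\nu_{2^n-1}$ on such a basis. By
\eqref{nu}, at every admissible valuation of $\cF_1$ we have
\begin{equation}\label{mu}
\val\mu_i=\delta\cdot\min_{j\neq i}\val\zeta_j,\qquad
\delta=\deg\nu_{2^n-1}.
\end{equation}
Put
$$\xi=\mu^2\zeta,\qquad a=\sum_i\theta_i\xi_i,\qquad c=\sum_i\xi_i,$$
and define fractional ideals of $H_1$ by
$$\fa=(\xi_i:i\in I),\quad \fb=(a,c),\quad
\fd_i=\fa^{-1}(\xi_j:j\ne i),\quad \fd=\prod_i\fd_i .$$
The ideals $\fa$, $\fb$, $\fd$ are stable under $\Gamma$. The $\fd_i$
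are integral and pairwise comaximal.

\begin{lem}\label{ideals}
The following hold.
\begin{enumerate}
\item There is an ideal $\fe$ of $H_1$ such that the ideals
$\gamma(\fe)$, $\gamma\in\Gamma$, are pairwise comaximal and
$\fd_0=\fe\,\rho(\fe)\cdots\rho^{q-1}(\fe)$.
\item We have $\fb\neq0$ and $a-\theta c\in\fb\fd_0$.
\item The elements $\xi_i(\theta_ic-a)$ have sum $0$ and generate
$\fa\fb\fd$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{prufer} we may regard the primes of $H_1$ as
admissible valuations. A prime contains $\fd_i$ exactly when $\xi_i$
has smaller value than every other $\xi_l$. We compare this with the
values of the $\zeta_l$, using \eqref{mu}.

If the least value of the $\zeta_l$ is attained at least twice, then
all the $\mu_l$ have the same value, and the prime contains no
$\fd_i$. Suppose it is attained only at $j$, and let $\Delta>0$ be its
difference from the next value. Then the $\mu_l$, $l\ne j$, all have
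the same value, and
$$\val\xi_j-\min_{l\ne j}\val\xi_l=(2\delta-1)\Delta>0 .$$
Hence the zero set of $\fd_i$ in $\Spec H_1$ is the union over
$j\ne i$ of the sets
$$Z_{ij}=\{\val\zeta_j<\val\zeta_i<\val\zeta_l
\text{ for all }l\ne i,j\}.$$
These sets are pairwise disjoint. They are closed, because
$\val f<\val g$ defines the zero set of the ideal $g\,(f,g)^{-1}$. So
$H_1/\fd$ is a direct product of rings indexed by the ordered pairs
$(i,j)$, which $\Gamma$ permutes freely. Choose one pair $(0,j)$ in
each orbit, and let $\fe$ be the kernel of the map from $H_1$ to the
product of the chosen factors.

(2) A monomial valuation with independent weights is admissible, and
by the above one of the $\xi_i$ has smaller value there than all the
others. So $c\ne0$. The inclusion is clear at primes not containing
$\fd_0$. At a prime containing $\fd_0$ we have $\fb=\fa$, and
$a-\theta c=\sum_{l\ne0}(\theta_l-\theta)\xi_l\in\fa\fd_0$.

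(3) The sum is $ac-ca=0$. Localize at a prime. The $\theta_i$ are
distinct constants, so $\theta_ic-a$ generates $\fb$ for all $i$ with
at most one exception. If the prime does not contain $\fd$, then at
least two of the $\xi_i$ generate $\fa$, and the claim follows. If it
contains $\fd_i$, then $\theta_lc-a$ generates $\fb=\fa$ for every
$l\ne i$. So the terms with $l\ne i$ generate $\fa\fb\fd$, and the
remaining term is minus their sum.
\end{proof}

\begin{thm}\label{solve}
There are a point $v\in\SB(B)(\Omega_0)$ and an element
$h\in1+\eps\cO$ fixed by $\rho$ such that
\begin{equation}\label{eq}
\sum_{i\in I}h_i\,\mu_i^2\,\zeta_i\,R_i(v)=0 .
\end{equation}
\end{thm}

\begin{proof}
Scale $\Theta^{-1}\kappa$ so that its second coordinate is $1$. This
gives
$$\kappa'=(\theta+\eps\alpha_1,\,1,\,\alpha_3,\dots,\alpha_q),\qquad
\alpha_l\in\cO,\qquad R(\Theta\kappa')=0 .$$
By Lemma \ref{ideals}(1) there is $\eta\in H_1$ congruent to $1$
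modulo $\fe$ and to $0$ modulo $\gamma(\fe)$ for $\gamma\ne1$. The
elements $\alpha_l'=\sum_{\gamma\in\Gamma}\gamma(\eta\alpha_l)$ are
fixed by $\Gamma$, and $\alpha_l'\equiv\alpha_l$ modulo $\fe\cO$. Put
$$w=(a+\eps\alpha_1'c,\;c,\;\alpha_3'c,\dots,\alpha_q'c),\qquad
v=\Theta w .$$
The vector $w$ is nonzero and fixed by $\Gamma$. By Lemma \ref{theta},
$v$ is fixed by the translations and $J\rho(v)=xv$. So $v$ is an
$\Omega_0$-point of $\SB(B)$.

By \eqref{Req} we have $\rho(R(v))=\chi R(v)$, where
$\chi=x^eb^{-e/q}$ is a unit of $\cO$ fixed by the translations. Put
$T^{(i)}=\xi_iR_i(v)$. It follows that each $\gamma\in\Gamma$ sends
$T^{(i)}$ to $T^{(\gamma i)}$ times a unit which does not depend
on $i$.

We claim that every $T^{(i)}$ lies in $\fc\cO$, where
$\fc=\fa\fb^e\fd$. The entries of $w$ and of $c\kappa'$ lie in
$\fb\cO$. By Lemma \ref{ideals}(2), those of $w-c\kappa'$ lie in
$\fb\fe\cO$. Since $R(\Theta c\kappa')=0$, we get
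$R(v)\in\fb^e\fe\cO$. Applying the powers of $\rho$ gives
$R(v)\in\fb^e\rho^l(\fe)\cO$ for all $l$. As $\fb$ is invertible and
the $\rho^l(\fe)$ are comaximal, $R(v)\in\fb^e\fd_0\cO$. Also
$\xi_0\in\fa\fd_j$ for every $j\neq0$, so
$\xi_0\in\fa\prod_{j\ne0}\fd_j$. This proves the claim for $i=0$, and
translation proves it for all $i$.

At $\eps=0$ the element $T^{(i)}$ becomes
$\xi_i(\theta_ic-a)\,\nu(a,c)$. By \eqref{nu}, $\nu(a,c)$ generates
$\fb^{e-1}$. So by Lemma \ref{ideals}(3) these elements generate $\fc$
and have sum $0$. An element of $\fc\cO$ which vanishes at $\eps=0$
lies in $\eps\fc\cO$, as one sees from its numerator in $\fc H'[\eps]$.
Hence $\sum_iT^{(i)}\in\eps\fc\cO$, and by Nakayama's lemma the
$T^{(i)}$ generate $\fc\cO$. Therefore
$$\sum_i(1+\eps f^{(i)})\,T^{(i)}=0$$
for some $f^{(i)}\in\cO$. Applying $\gamma$ gives the same relation
with $\gamma(f^{(\gamma^{-1}i)})$ in place of $f^{(i)}$. Averaging
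over $\Gamma$, we may assume $\gamma(f^{(i)})=f^{(\gamma i)}$. Now
take $h=1+\eps f^{(0)}$.
\end{proof}

\section{\textbf{A generic example}}

We keep the notation of Section \ref{one}. We now build a division
algebra $D$ of exponent $2$ for which multiplication of $\zeta$ by
$h\mu^2$ lifts to $\SB(D)$.

\subsection{\textbf{The division algebra}} \ \\
Apply Proposition \ref{ratio} to $\phi$ and the element $h$ of Theorem
\ref{solve}, choosing $m$ so that $8$ divides $\dim\psi$. Each
$\gamma(u_j)$, $\gamma\in\Gamma$, has a unique square root with
constant term $1$ in $K(s)((\eps))$. Let $K_1$ be the field generated
over $K(s,\eps)$ by these roots. It is stable under $\Gamma$; let
$F_1$ be the fixed field. Then $K_1=K\otimes_kF_1$, so
$$[F_1:k(s,\eps)]=[K_1:K(s,\eps)]$$
is a power of $2$. Let $C$ be the Clifford algebra of $\psi$ over
$F_1$. By Remark \ref{clifford}, the Clifford algebra of $\psi$ is a
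division algebra over $K(s)$, hence also over $K(s)((\eps))$. So
$C_{K_1}$ is a division algebra.

Write $K=L(\sqrt{d_1},\dots,\sqrt{d_n})$ with $d_j\in L$. Let $F$ be
obtained from $F_1$ by adjoining $nq$ indeterminates, regarded as the
coordinates of $n$ generic elements $z_1,\dots,z_n$ of $LF$. Consider
the Brauer class
$$\cores_{LF/F}\sum_{j=1}^n(d_j,z_j).$$
It is killed by $2$. Its restriction to $EF$ is the corestriction from
$KF$ of a split class, so $EF$ splits it. It is therefore represented
by an algebra $D_0$ of degree $2^n$ containing $EF$. By
\cite[(4.14)]{KMRT}, the identity of $EF$ extends to an orthogonal
involution of $D_0$. Put
$$D=D_0\otimes_FC_F,$$
and let $\sigma$ be the product of the two orthogonal involutions.

\begin{prop}\label{division}
$A=D\otimes_FB_F$ is a division algebra.
\end{prop}

\begin{proof}
The field $F$ is reached from $k(\eps)$ by purely transcendental
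extensions and an extension whose degree is a power of $2$. Since $q$
is odd, $B_F$ is a division algebra.

The field $LF$ is the rational function field over $LF_1$ in the $nq$
elements $\rho^l(z_j)$. Over it the class of $D$ is
$$[C]+\sum_{j,l}\big(\rho^l(d_j),\rho^l(z_j)\big).$$
The square roots of the $\rho^l(d_j)$ generate $K_1$ over $LF_1$. By
Theorem \ref{index}, the index of $D_{LF}$ is
$2^n\ind(C_{K_1})=\deg(D)$. So $D$ is a division algebra, and its
degree is prime to $q$.
\end{proof}

\subsection{\textbf{The rational map}} \ \\
As $\sigma$ is orthogonal, the map $\pi\mapsto\pi D$ identifies the
variety of lines spanned by $\sigma$-symmetric elements of rank one
with $\SB(D)$. For such an element $\pi$, defined over a field
$\Omega\supset F$, define $Q(\pi)\in E\otimes_k\Omega$ by
$$\Tr_{E/k}(f\,Q(\pi))=\Trd(f\pi)\qquad\text{for all }f\in E .$$
Suppose $g\in D_\Omega^\times$ commutes with $E$ and
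$\sigma(g)g\in E\otimes_k\Omega$. Since
$\Trd(fg\pi\sigma(g))=\Trd(f\sigma(g)g\pi)$, we have
\begin{equation}\label{mult}
Q(g\pi\sigma(g))=\sigma(g)g\cdot Q(\pi).
\end{equation}

Over an algebraic closure, $\sigma$ is adjoint to a quadratic space,
and the idempotents of $E$ split this space into an orthogonal sum of
nonzero subspaces indexed by $I$. If $\pi=p\otimes p$ and $p$ has
components $p_i$, then the components of $Q(\pi)$ are
$Q_i(\pi)=\langle p_i,p_i\rangle$. Hence $Q$ defines a dominant
rational map from $\SB(D)$ to the projective space of $EF$.

\begin{thm}\label{main}
$\cdim(A)\le(\deg(D)-1)+(q-1)-1$. In particular, Conjecture \ref{conj}
is false.
\end{thm}

\begin{proof}
Let $X=\SB(D)\times\SB(B_F)$ and $\Omega=F(X)$. Let $\pi$ represent
the generic point of $\SB(D)$, with $\Trd(\pi)=1$. Since $Q$ is
dominant, $Q(\pi)$ is a generic element of trace $1$. So we may embed
$\Omega_0$ in $\Omega$ by sending $\zeta$ to $Q(\pi)$ and $y$ to the
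generic point of $\SB(B_F)$.

The field $K\otimes_k\Omega$ then contains $\cF$ and $K_1$. By
Proposition \ref{ratio}, the form $\psi\perp-h\psi$ is isotropic over
it. This form is defined over the subfield $E\otimes_k\Omega$, and the
extension has odd degree $q$. By Theorem \ref{springer} the form is
isotropic over $E\otimes_k\Omega$. So there are vectors $G',G''$ over
$E\otimes_k\Omega$ with $\psi(G')=h\,\psi(G'')\ne0$. Put
$$g=\mu\,G'\,G''^{-1}\in E\otimes_kC_\Omega\subset D_\Omega .$$
Then $g$ commutes with $E$ and $\sigma(g)g=h\mu^2$. By \eqref{mult},
the point $\pi'=g\pi\sigma(g)$ of $\SB(D)$ satisfies
$Q(\pi')=h\mu^2\zeta$.

Let $v$ be as in Theorem \ref{solve}. The pair
$(\pi',v)\in X(\Omega)$ is a rational map $X\dashrightarrow X$ over
$F$. By \eqref{eq} it satisfies
$$\sum_{i\in I}Q_i(\pi')\,R_i(v)=0 .$$
This is a nontrivial equation on $X_{KF}$, because the $Q_i$ are
linearly independent and the $R_i$ are nonzero. So the map is not
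dominant, and $\cdim(X)<\dim X$. Now use Remark \ref{split} and
Proposition \ref{division}.
\end{proof}

\subsection{\textbf{The general case}} \ \\
The example can be enlarged to any odd part.

\begin{cor}
Let $q_1,\dots,q_l$ be powers of distinct odd primes, with $l\geq1$
and all $q_i>1$. For every sufficiently large $N$ there is a central
division algebra $A$ of degree $2^Nq_1\cdots q_l$ with
$$\cdim(A)<(2^N-1)+(q_1-1)+\dots+(q_l-1).$$
Its center can be chosen finitely generated over any given field of
characteristic zero.
\end{cor}

\begin{proof}
Take $q=q_1$. Let $K_0$ be the function field of the regular
representation of $\Gamma$ over the given field, and let
$k_0=K_0^\Gamma$. Then $F$ is finitely generated.

Adjoin more indeterminates to $F$ and tensor $D$ with generic
quaternion algebras, each with an orthogonal involution. This raises
$\deg(D)$ to any larger power $2^N$. The algebra remains a division
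algebra, and the proof of Theorem \ref{main} applies without change.

Finally, for $i\geq2$ tensor with the cyclic algebra given by an
indeterminate and a generic cyclic extension of degree $q_i$. The
cyclic extension is purely transcendental over the previous center, so
the previous factors remain division algebras. The degrees are
coprime, so the product is a division algebra. By Remark \ref{split},
each new factor raises the canonical dimension by at most $q_i-1$.
\end{proof}

\begin{rem}
The algebra $D$ has exponent $2$, and we have not estimated $N$. The
construction does not determine the exact value of $\cdim(A)$. Nor
does it decide whether the conjectured formula holds for the universal
division algebra of a given degree.
\end{rem}

\end{document}
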